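\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{mainthm}{Theorem}

\newcommand{\C}{\mathbf{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\mi}{\mathsf{i}}
\newcommand{\mj}{\mathsf{j}}
\newcommand{\mpr}{\mathsf{p}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
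\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Quantization of group-valued moment maps, and line defects in skein theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth affine quasi-Poisson variety for a reductive group $G$ admits a formal quantization in the representation category of the quantum group, and that any group-valued moment map can be quantized along with it. Every such moment map thus gives a braided module category, and hence a line defect in skein theory. For a quasi-Hamiltonian variety $X$, we show that the quantizations are classified by $H^2_G(X)[[\hbar]]$. Along the way, we quantize all Poisson actions of semisimple Poisson--Lie groups on smooth affine varieties.
\end{abstract}
\maketitle

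\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Line defects in the skein theory of a reductive group $G$ are labelled by braided module categories over $\Rep_q(G)$. Chen, Jordan and Romaidis \cite{CJR} attach to each such category a TQFT of 3-manifolds with embedded tangles, and they propose these theories as counterparts of the boundary conditions in relative Langlands duality \cite{BZSV}. Those boundary conditions are geometric, so the proposal needs a passage from geometry to braided module categories. They divide it into two steps,
\[
\text{Hamiltonian spaces}\ \rightsquigarrow\ \text{quasi-Hamiltonian spaces}\ \rightsquigarrow\ \text{braided module categories},
\]
and leave existence and uniqueness open for both. Their examples come from symmetric pairs, where a quantization was already available \cite{BK,Kol}.

The second step is the problem of quantizing the group-valued moment maps of Alekseev--Malkin--Meinrenken \cite{AMM}. In this paper we solve it for all smooth affine varieties, with $q=e^{\hbar/2}$ a formal parameter. Existence holds in the wider setting of \cite{AKSM}, which we now recall. Fix a nondegenerate invariant symmetric tensor $t=\sum e_i\otimes e_i\in\g\otimes\g$, and put $\phi=[t_{12},t_{23}]$.

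\begin{definition}\label{def:qP}
A \emph{quasi-Poisson structure} on a smooth affine $G$-variety $X$ is a $G$-invariant skew biderivation of $\Ocal(X)$ such that
\begin{equation}\label{eq:jacobi}
\{\{a,b\},c\}+\{\{b,c\},a\}+\{\{c,a\},b\}=\tfrac14\phi(a,b,c).
\end{equation}
A \emph{moment map} is a morphism $\mu:X\to G$, equivariant for conjugation, whose matrix $\mu_V\in\End(V)\otimes\Ocal(X)$ in each finite dimensional representation $V$ satisfies
\begin{equation}\label{eq:moment}
\{\mu_V,a\}=\tfrac12\sum_i(e_i\mu_V+\mu_Ve_i)\,e_i(a).
\end{equation}
We call $(X,\mu)$ \emph{quasi-Hamiltonian} if the vector fields $\{a,-\}$ and $e_i$ span every tangent space.
\end{definition}

The last notion is equivalent to the one defined by 2-forms in \cite{AMM}; see \cite{AKSM,ABM}. A \emph{quantization} of $X$ is a star product making $\Ocal(X)[[\hbar]]$ an algebra in $\Rep_q(G)$. Precise definitions, including that of a quantum moment map, are in Section~\ref{sec:pre}.

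\begin{mainthm}[Proposition~\ref{prop:algebra} and Theorem~\ref{thm:moment}]\label{thm:A}
Let $G$ be a connected reductive group and let $X$ be a smooth affine quasi-Poisson $G$-variety.
\begin{enumerate}
\item $X$ admits a quantization $A$.
\item If $\mu:X\to G$ is a moment map, then $A$ can be chosen to carry a quantum moment map deforming $\mu$. If $G$ is semisimple, every quantization carries exactly one.
\end{enumerate}
\end{mainthm}

In case (2), the free $A$-modules form a balanced braided module category over $\Rep_q(G)$ (Proposition~\ref{prop:brmod}). By \cite[Theorem 2]{CJR}, every smooth affine quasi-Hamiltonian variety therefore gives a skein TQFT with line defects over $\C[[\hbar]]$.

\subsection{Uniqueness}

For quasi-Hamiltonian varieties we also determine all quantizations. When $G$ is trivial, the statement is the familiar classification of star products on a symplectic variety.

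\begin{mainthm}[Section~\ref{sec:class}]\label{thm:B}
Let $(X,\mu)$ be a smooth affine quasi-Hamiltonian $G$-variety. The equivalence classes of quantizations of $X$ with a quantum moment map deforming $\mu$ are in bijection with $H^2_G(X;\C)[[\hbar]]$. In particular, there is a single class if and only if $H^2_G(X;\C)=0$.
\end{mainthm}

\subsection{Poisson actions}

A classical $r$-matrix turns a quasi-Poisson variety into a Poisson variety with a Poisson action. We deduce the first part of Theorem~\ref{thm:A} from a result on such actions, of which the following is a special case.

\begin{mainthm}[Theorem~\ref{thm:action}]\label{thm:C}
Let $G$ be semisimple, with an arbitrary Lie bialgebra structure on $\g$, and let $U_\hbar\g$ be its Etingof--Kazhdan quantization. Let $G$ act on a smooth affine Poisson variety $X$, and suppose that the action of $\g$ is Poisson. Then $X$ has a star product for which the action deforms to a $U_\hbar\g$-module algebra structure.
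\end{mainthm}

This covers, for example, every affine Poisson homogeneous space of $G$.

The proof uses Tamarkin's observation that the Hochschild cochains of $\Ocal(X)$ generate a bialgebra which is itself the quantization of a Lie bialgebra. It is enough to map $\g$ to that Lie bialgebra. Formality gives such a map up to homotopy, and Whitehead's lemma removes the homotopy.

The moment map is then quantized by obstruction theory. The obstructions involve the quasi-Poisson cohomology of $X$, which we cannot compute. However, a classical moment map forces $G$ to act trivially on this cohomology in the relevant degrees. As a result, the only possible obstructions come from the centre of $G$, and we deal with those while constructing the star product.

\subsection{Relation to earlier work and outlook}

Quantizations of quasi-Poisson manifolds were defined by Enriquez--Etingof \cite{EE1}; see \cite{Pul} for a recent account. Halbout \cite{Hal} used formality to prove existence for a class of quasi-Poisson manifolds with a free action. Explicit constructions are known for conjugacy classes and related homogeneous spaces \cite{DM,EEM}, for moduli of flat connections \cite{LS2}, for multiplicative quiver varieties \cite{Jor}, and for symmetric pairs \cite{BK,Kol}. Uniqueness for symmetric pairs is studied in \cite{DNTY}, and further braided module categories are constructed in \cite{FRS}. The link between braided module categories and quantum moment maps is due to Ben-Zvi--Brochier--Jordan \cite{BZBJ}.

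The closest general result is Pridham's quantization of derived Poisson and 1-shifted coisotropic structures \cite{Pri}. It produces curved, homotopical deformations, which to our knowledge have not been identified with algebras in $\Rep_q(G)$. For trivial $G$, Theorem~\ref{thm:A} is the affine case of Kontsevich's theorem \cite{Kon}.

We borrow several ideas. The use of Lie bialgebras in formality is Tamarkin's \cite{Tam1,Tam2}. Proposition~\ref{prop:zigzag} is the formality theorem of Dolgushev--Tamarkin--Tsygan \cite{DTT}, and we repeat their argument in order to keep track of its symmetries. The differential of Section~\ref{subsec:complex} is due to Li-Bland--\v{S}evera \cite{LS1}. Section~\ref{sec:class} follows the pattern of the symplectic case \cite{BCG}.

Our results are formal in $\hbar$. We do not claim that the quantizations have finitely generated forms over $\C[q^{\pm1}]$, and we do not treat the first of the two steps above.

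\subsubsection*{Conventions}
\begin{itemize}
\item We work over $\C$. The variety $X$ is smooth and affine, and $O=\Ocal(X)$.
\item The group $G$ is connected reductive, with derived group $G'$ and connected centre $Z$, so that $\g=\g'\oplus\z$. Repeated indices on the $e_i$ are summed.
\item We put $\Gamma=\Hom(G,\mathbf{G}_m)$ and $\xi_\chi=d\chi(e_i)e_i$ for $\chi\in\Gamma$. This identifies $\Gamma\otimes\C$ with $\z$.
\item For $x\in(U\g)^{\otimes n}$, the function $x(a_1,\dots,a_n)$ is obtained by acting and then multiplying.
\item Vector fields and brackets act entrywise on $\End(V)\otimes O$. Thus $\kappa\in\End(V)\otimes O$ is $G$-invariant exactly when $e_i(\kappa)=-[e_i,\kappa]$ for all $i$.
\end{itemize}

\section{Prerequisites}\label{sec:pre}

This section defines the objects to be constructed and collects the tools from quasi-Poisson geometry and Lie bialgebras that we need.

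\subsection{Quantizations}

Fix a Drinfeld associator $\Phi=1+\frac{\hbar^2}{24}\phi+\cdots$. The Drinfeld category $\widehat\A$ has rational $G$-modules as objects, morphism spaces $\Hom_G(V,V')[[\hbar]]$, associativity constraint $\Phi$, and braiding $c=\mathrm{flip}\circ e^{\hbar t/2}$. Its finite dimensional objects form a ribbon category $\A$, which is equivalent to $\Rep_q(G)$ over $\C[[\hbar]]$ by \cite{Dri}. Since $\z$ is central, $\Phi$ depends only on the component $t'\in\g'\otimes\g'$ of $t$.

\begin{definition}
A \emph{quantization} of a quasi-Poisson variety $X$ is an algebra $A=(O,*)$ in $\widehat\A$ with unit $1$, such that $*=\sum\hbar^nm_n$ is a series of bidifferential operators, $m_0$ is the product of $O$, and $m_1(a,b)-m_1(b,a)=\{a,b\}$. An \emph{equivalence} is an isomorphism of algebras $1+\hbar S_1+\cdots$ given by $G$-invariant differential operators.
\end{definition}

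\subsection{Quantum moment maps and braided module categories}

For $V\in\A$, the right $A$-module $V\otimes A$ has two bimodule structures. We write $F^+(V)$ for the one whose left action $\lambda^+$ moves $A$ past $V$ by $c_{A,V}$, and $F^-(V)$ for the one whose left action $\lambda^-$ uses $c_{V,A}^{-1}$. Both $F^\pm$ are monoidal functors from $\A$ to $A$-bimodules.

The right module endomorphisms of $V\otimes A$ form the space $(\End(V)\otimes O)^G[[\hbar]]$. Modulo $\hbar^2$ the associator is trivial, composition is the $*$-product of matrices, and the left actions are given by the matrices
\begin{equation}\label{eq:lambda}
\lambda^\pm(a)\equiv a\pm\tfrac\hbar2\,e_i\otimes e_i(a)\pmod{\hbar^2}.
\end{equation}

\begin{definition}
A \emph{quantum moment map} deforming $\mu$ is a monoidal natural isomorphism $K:F^-\to F^+$ such that $K_V\equiv\mu_V$ modulo $\hbar$.
\end{definition}

By \eqref{eq:lambda}, the left linearity of $K_V$ modulo $\hbar^2$ is precisely \eqref{eq:moment}. The matrix coefficients of $K$ give the homomorphism from the reflection equation algebra to $A$ that is called the quantum moment map in \cite{BZBJ}.

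\begin{prop}[cf.\ \cite{BZBJ}]\label{prop:brmod}
A quantum moment map makes the category $\M$ of right $A$-modules $U\otimes A$, $U\in\A$, into a balanced braided module category over $\A$. Modulo $\hbar$, it is the category of equivariant bundles $U\otimes\Ocal_X$, with the braiding of $V$ around the defect given by $\mu_V$.
\end{prop}

\begin{proof}
For $M\in\M$, the maps $c_{M,V}$ and $c_{V,M}^{-1}$ identify $M\otimes_AF^+(V)$ and $M\otimes_AF^-(V)$ with $V\otimes M$. So $1\otimes_AK_V$ defines a natural automorphism $e_{V,M}$ of $V\otimes M$, with $e_{V,A}=K_V$. Suppressing associators, the axioms to be checked are
\[
e_{V,U\otimes M}=c_{U,V}(1\otimes e_{V,M})c_{V,U},\qquad
e_{V\otimes V',M}=c_{V,V'}^{-1}(1\otimes e_{V,M})c_{V,V'}(1\otimes e_{V',M}).
\]
The first follows from the hexagon identity. The second is the monoidality of $K$ when $M=A$, and then follows for $M=U\otimes A$ from the first and the braid relation. A balancing exists by \cite[Theorem 3.12]{BZBJ}.
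\end{proof}

\subsection{The quasi-Poisson complex}\label{subsec:complex}

Let $T=\bigwedge_O\Der(O)$ be the algebra of polyvector fields on a quasi-Poisson variety. Let $d_\pi$ be the Lichnerowicz operator of the bracket, and let $\Lie_i$ be the Lie derivative along $e_i$. Put
\[
\langle a,b\rangle=\{a,b\}-\tfrac12e_i(a)e_i(b),\qquad H_a=\langle a,-\rangle,\qquad \partial=d_\pi-\tfrac12e_i\wedge\Lie_i .
\]
Then $\partial$ is an equivariant derivation of $T$, equal to $d_\pi$ on $T^G$. On a function $b$ we have $(\partial b)(a)=\langle a,b\rangle$, and on a vector field $P$ we have
\begin{equation}\label{eq:dP}
(\partial P)(a,a')=\{a,Pa'\}-\{a',Pa\}-P\{a,a'\}-\tfrac12e_i(a)(\Lie_iP)(a')+\tfrac12e_i(a')(\Lie_iP)(a).
\end{equation}
Define an algebra map $\sigma:\Omega^\bullet(X)\to T$ by $\sigma(\omega)(a_1,\dots,a_p)=\omega(H_{a_1},\dots,H_{a_p})$.

\begin{lem}\label{lem:complex}
\leavevmode
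\begin{enumerate}
\item We have $\partial\partial b=0$ for $b\in O$, and $\partial\sigma=\sigma d$.
\item If $X$ has a moment map, then $G$ acts trivially on $H^0(T,\partial)$ and $H^1(T,\partial)$.
\item If $X$ is quasi-Hamiltonian, then $\sigma$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $P=\partial b$ in \eqref{eq:dP}, and use $\Lie_iP=\partial(e_ib)$. The terms with two brackets sum to $-\frac14\phi(a,a',b)$ by \eqref{eq:jacobi}. The terms with one bracket cancel, by invariance of the bracket. The remaining terms sum to $\frac14e_j(a)e_i(a')[e_i,e_j](b)=\frac14\phi(a,a',b)$. So $\partial\partial b=0$. As $\sigma(db)=\partial b$, the identity $\partial\sigma=\sigma d$ holds on the generators $b$ and $db$, and hence everywhere.

(2) Take a faithful representation $V$ and write $\mu$ for $\mu_V$. From \eqref{eq:moment} and $e_i(\mu)=-[e_i,\mu]$ we obtain
\begin{equation}\label{eq:inner}
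\langle\mu,a\rangle\mu^{-1}=e_i\otimes e_i(a).
\end{equation}
So $\partial a=0$ implies that $a$ is invariant. For a vector field $P$, define the matrices
\[
x=e_i\otimes e_i(a),\qquad L=e_i\otimes(\Lie_iP)(a),\qquad p=P(\mu)\mu^{-1}.
\]
By \eqref{eq:moment}, the first three terms of $(\partial P)(\mu,a)$ in \eqref{eq:dP} sum to
\[
\tfrac12(L\mu+\mu L)-\{a,p\}\mu+\tfrac12[p,x]\mu .
\]
Since $(\Lie_iP)(\mu)=e_i(p)\mu+[e_i,p]\mu$, the last two sum to
\[
\tfrac12[L,\mu]+\tfrac12e_i(a)e_i(p)\mu+\tfrac12[x,p]\mu .
\]
Hence $(\partial P)(\mu,a)=(L-\langle a,p\rangle)\mu$. If $\partial P=0$, this says that $e_i\otimes\Lie_iP=\partial p$, so each $\Lie_iP$ is exact.

(3) By \eqref{eq:inner}, the $O$-span of the $H_a$ contains the $e_i$. It then contains the fields $\{a,-\}$, so it is all of $\Der(O)$. Thus $da\mapsto H_a$ is an isomorphism of vector bundles, and so is its transpose $\sigma$.
\end{proof}

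\subsection{Lie bialgebras and their quantization}

For a graded vector space $W$, let $\TT(W)$ be the tensor coalgebra on $W[1]$, and let $\LL(W)=\bigoplus_{k\geq1}\LL_k(W)$ be the cofree conilpotent Lie coalgebra on $W[1]$. It is spanned by words in $W[1]$ modulo shuffles, and the kernel of its cobracket $\delta$ is $W[1]$. A dg Lie bialgebra structure on $\LL(W)$ is determined by the projections to $W[1]$ of its differential and its bracket,
\[
d_k:\LL_k(W)\to W[1],\qquad l_{k,m}:\LL_k(W)\otimes\LL_m(W)\to W[1].
\]

We will use the following standard facts \cite{Tam1,Hin,LV}. Gerstenhaber algebras are regarded as nonunital. A dg Gerstenhaber algebra $W$ makes $\LL(W)$ a dg Lie bialgebra, in which $d_1$, $d_2$ and $l_{1,1}$ are its differential, product and bracket, and all other components vanish. This functor has a left adjoint on conilpotent dg Lie bialgebras. It is the Chevalley--Eilenberg algebra $\Ch(\fl)=S^{>0}(\fl[-1])$ of the cobracket, with the bracket of $\fl$ extended by the Leibniz rule. For any dg Lie coalgebra structure on $\LL(W)$, the inclusion $(W,d_1)\to\Ch\LL(W)$ is a quasi-isomorphism.

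Etingof and Kazhdan \cite{EK1,EK2} construct from $\Phi$ a bialgebra structure $Q(\fl)$ on $S(\fl)$, given by universal formulas in the bracket and cobracket of a Lie bialgebra $\fl$. The formulas are finite sums on each element if $\fl$ is conilpotent, and they apply to dg Lie bialgebras over any commutative $\C$-algebra. For a Lie bialgebra $(\fa,\delta)$, the quantization $U_\hbar\fa$ is the limit of the $Q(\fa[\hbar]/\hbar^n,\hbar\delta)$.

\begin{thm}[Etingof--Kazhdan, Tamarkin]\label{thm:EKT}
\leavevmode
\begin{enumerate}
\item Let $r\in\g'\otimes\g'$ solve the classical Yang--Baxter equation with $r+r^{21}=t'$, and put $\delta\xi=[\Delta\xi,r]$. There is a counital twist $J=1+\frac\hbar2r+\cdots$ in $(U\g')^{\otimes2}[[\hbar]]$ which trivializes $\Phi$, and there is an isomorphism of Hopf algebras $U_\hbar\g'\cong(U\g'[[\hbar]],J^{-1}\Delta J)$ equal to the identity modulo $\hbar$.
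\item Let $W$ be a dg brace algebra with cup product, so that $\TT(W)$ is a dg bialgebra. There is a dg Lie bialgebra structure on $\LL(W)$, and an isomorphism of dg bialgebras
\[
Q(\LL(W))\cong\TT(W)
\]
which is the identity on $W[1]$. Both are given by universal multilinear expressions in the operations of $W$. Moreover $d_1$ is the differential of $W$, $l_{1,1}$ is the Gerstenhaber bracket, and $d_2$ induces the cup product on cohomology.
\end{enumerate}
\end{thm}

Part (1) is \cite[Section 6]{EK1}. Part (2) is the dequantization of $\TT(W)$ by which \cite{Tam1} and \cite{Hin} compare the two kinds of structure. It uses only the invertibility of $Q$, which holds for every quantization functor \cite{EE2}. (The dequantization is cofree because, for the filtration by length, its associated graded is the dequantization of the shuffle algebra.)

We need one more property of $Q$.

\begin{lem}\label{lem:cocentral}
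Let $x\in\fl$ satisfy $\delta x=0$. Then the derivation of $Q(\fl)$ induced by $\ad x$ is the commutator with $x$.
\end{lem}

\begin{proof}
We recall the product from \cite[Part II]{EK1}. The space $Q(\fl)$ consists of the Drinfeld--Yetter morphisms $M_-\to M_+^*\widehat\otimes M_-$, where $M_-=U\fl$. It is identified with $U\fl$ by evaluating on the generator of $M_-$ and pairing with the $\fl$-invariant generator of $M_+$. The product of two morphisms is their composite, followed by the associator and the multiplication of $M_+^*$.

As $\delta x=0$, right multiplication $R_x$ is a Drinfeld--Yetter endomorphism of $M_-$, and $x$ corresponds to $1\otimes R_x$. The unit of $M_+^*$ spans a trivial module, so the associator drops out of both products of $x$ with an element $y$. These products are therefore $y\circ R_x$ and $(1\otimes R_x)\circ y$, which correspond to $xy$ and $yx$ in $U\fl$. Their graded difference is $(\ad x)(y)$.
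\end{proof}

\section{Quantization of Poisson actions}\label{sec:action}

In this section we prove Theorem~\ref{thm:C}, in a form which also keeps track of a torus and its moment map. Throughout the section $X$ is a Poisson variety, and star products are associative in the ordinary sense.

Let $(\fa,\delta)$ be a finite dimensional Lie bialgebra. An action $\rho:\fa\to\Der(O)$ is \emph{Poisson} if
\begin{equation}\label{eq:poisson-action}
\xi\{a,b\}-\{\xi a,b\}-\{a,\xi b\}=(\delta\xi)(a,b)\qquad(\xi\in\fa).
\end{equation}
Suppose that a torus $Z$ also acts on $X$, preserving the bracket and commuting with $\fa$. Let $\mu_1,\dots,\mu_\ell\in O$ be units, invariant under $\fa$ and $Z$, and write $f_j=\log\mu_j$. This symbol can be inserted in any differential operator that kills constants. Assume that $\{f_j,-\}$ is the vector field of an element $\zeta_j\in\z$.

\begin{thm}\label{thm:action}
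Suppose that $\rho$ is Poisson and that $H^2(\fa,O^Z)=0$. Then there exist
\begin{enumerate}
\item a $Z$-invariant star product $*$ on $O[[\hbar]]$ with unit $1$, quantizing the bracket;
\item a $U_\hbar\fa$-module algebra structure on $(O[[\hbar]],*)$, by $Z$-invariant differential operators, deforming $\rho$;
\item $U_\hbar\fa$-invariant elements $\tilde f_j\in f_j+\hbar O^Z[[\hbar]]$ such that $\tilde f_j*a-a*\tilde f_j=\hbar\zeta_j(a)$ for all $a$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:C} is the case of trivial $Z$ and $\ell=0$. There $O$ is a sum of finite dimensional modules, and $H^2(\g,O)=0$ by Whitehead's lemma.

\subsection{Formality}

Let $D$ be the dg brace algebra of polydifferential Hochschild cochains of $O$ which vanish when any argument is $1$. The product of $\TT(D)$ has the braces $P\{P_1,\dots,P_n\}$ as its components, and the differential is the commutator with $m_0$. By the Hochschild--Kostant--Rosenberg theorem, we identify the Gerstenhaber algebra $H(D)$ with $T$. We write $\pi\in T^2$ for the class of the cochain $\frac12\{-,-\}$.

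The operators $\iota_j=[f_j,-]$ insert $f_j$ into a cochain. They are anticommuting odd derivations of all the operations of $D$, and they commute with $Z$.

\begin{prop}[after \cite{DTT}]\label{prop:zigzag}
There are dg Gerstenhaber algebras $C$ and $E$, and morphisms of dg Lie bialgebras
\[
\LL(D)\xrightarrow{\ \mi\ }\LL(C)\xleftarrow{\ \mj\ }\LL(E)\xrightarrow{\ \mpr\ }\LL(T),
\]
with the following properties.
\begin{enumerate}
\item The maps $\mj$ and $\mpr$ come from morphisms of dg Gerstenhaber algebras, and $\mpr:E\to T$ is a surjective quasi-isomorphism. The linear part $\mi_1:D\to C$ of $\mi$ is a quasi-isomorphism, and $H(\mj)=H(\mi_1)H(\mpr)$.
\item For $W=D,C,E,T$, the Lie algebra $O[1]\oplus\Der(O)$ is contained in the cocycles of $W[1]$, and the three maps restrict to the identity on it.
\item The torus $Z$ acts rationally on the diagram, and the $\iota_j$ act on it by anticommuting derivations. Both act letter by letter and extend the given actions on $O[1]\oplus\Der(O)$. The infinitesimal action of $\zeta\in\z$ is $\ad\zeta$.
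\end{enumerate}
\end{prop}

\begin{proof}
Give $\LL(D)$ the structure of Theorem~\ref{thm:EKT}(2). For a vector field $\eta$, the commutator with $\eta$ in $\TT(D)$ is the Lie derivative, applied letter by letter. By Lemma~\ref{lem:cocentral}, the same is true of $\ad\eta$ on $\LL(D)$.

Let $\fk$ be the span of the words with letters in $O[1]\oplus\Der(O)$, of which at most one is a vector field. It is a dg Lie subbialgebra of $\LL(T)$. We claim that it is also one of $\LL(D)$, with the same structure. It suffices to compare the components $d_k$ and $l_{k,m}$ on $\fk$.

The components $d_1$, $d_2$ and $l_{1,1}$ agree, because the cocycles in $D^0\oplus D^1$ are exactly $T^0\oplus T^1$. In $D[1]$, functions have degree $-1$, vector fields have degree $0$, and there is nothing in lower degrees. So the only other components that can be nonzero on $\fk$ are
\[
l_{2,1}(a|\xi,\ \eta)\quad\text{and}\quad d_3(a|b|\xi),\qquad a,b\in O,\quad\xi,\eta\in\Der(O).
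\]
The first vanishes because $\ad\eta$ preserves the length of words. The second is a universal expression in braces and cup products, so it equals $\alpha\,a\xi(b)+\beta\,b\xi(a)$ for constants $\alpha,\beta$ independent of $X$. The equation $d^2=0$ on the word $a|b|c|\xi$ gives
\[
0=a\,d_3(b|c|\xi)-d_3(ab|c|\xi)+d_3(a|bc|\xi)-d_3(a|b|c\xi)=\alpha\,ab\,\xi(c)-\beta\,bc\,\xi(a).
\]
Hence $\alpha=\beta=0$, which proves the claim.

Put $C=\Ch\LL(D)$ and $E=\Ch(\fk)$. Let $\mi$ be the unit of the adjunction, let $\mj$ be induced by $\fk\subset\LL(D)$, and let $\mpr$ be adjoint to $\fk\subset\LL(T)$. Properties (2) and (3) hold by naturality, since $Z$ and the $\iota_j$ preserve $\fk$. As $T$ is generated by $O$ and $\Der(O)$, the map $\mpr$ is surjective.

To see that $\mpr$ is a quasi-isomorphism, write $E=\bigoplus E_w$, where $w$ counts the letters which are vector fields. Then $E_0\oplus E_1$ is the part of weight at most one in the bar-cobar resolution of $T$. So $E_0\to O$ and $E_1\to\Der(O)[-1]$ are quasi-isomorphisms. Let $E_0^+$ and $O^+\cong\C\times O$ be obtained by adjoining units. The $E_0^+$-module $E_1$ is semifree, by the filtration by word length, and $E_w=S^w_{E_0^+}(E_1)$ for $w\geq1$. Therefore $E_w$ is quasi-isomorphic to $S^w_{O^+}(O^+\otimes_{E_0^+}E_1)$. The complex $O^+\otimes_{E_0^+}E_1$ is a bounded above free resolution of the projective $O^+$-module $\Der(O)[-1]$, so it is homotopy equivalent to that module. Symmetric powers preserve homotopy equivalences in characteristic zero, and so $E_w\to T^w[-w]$ is a quasi-isomorphism.

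Finally, $H(\mj)H(\mpr)^{-1}$ and $H(\mi_1)$ are algebra maps which agree on $O$ and $\Der(O)$. Hence they are equal.
\end{proof}

From now on we replace $D,C,E,T$ by their $Z$-invariants, keeping the same letters. Property (1) persists, and each $\zeta_j$ becomes central. We also need the path object $I=C\otimes\C[\tau,d\tau]$, with its two evaluations $\ev_0,\ev_1:I\to C$.

For each of these five algebras $W$, define a dg Lie bialgebra over $\C[\hbar]$ by adjoining elements $f_j$ of degree $-1$ to $\LL(W)[\hbar]$, with
\[
[f_j,w]=\iota_jw,\qquad[f_i,f_j]=0,\qquad\delta f_j=0,\qquad df_j=-\hbar\zeta_j .
\]
We call it $\LL^+(W)$. Its differential is a derivation because the $\zeta_j$ are central and $\iota_i\zeta_j=0$. All our morphisms extend by $f_j\mapsto f_j$.

\subsection{The deformation problem}

Let $B=\bigwedge\fa^*\otimes\C[u_1,\dots,u_\ell]$, with $u_j$ in degree $2$. Then $B[\hbar]$ is a dg Gerstenhaber algebra. Its differential is the Chevalley--Eilenberg differential of $\fa$, its bracket is dual to $\hbar\delta$, and the $u_j$ are closed and central.

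Dualize its Lie bialgebra $\LL(B)[\hbar]$ separately in each length and degree. The result is a dg Lie bialgebra $\fF$ over $\C[\hbar]$. As a Lie algebra it is free on
\[
N=\textstyle\bigoplus_{p,s\geq0}\bigwedge^p\fa\otimes S^s\langle y_1,\dots,y_\ell\rangle,
\]
where the summand $(p,s)$ has degree $1-p-2s$. We write $\mathbf 1$ for the generator with $p=s=0$. The cobracket maps $N$ to $\hbar\,N\otimes N$. It is $\hbar\delta$ on $\fa$, and it kills $\mathbf 1$ and the $y_j$.

The differential expresses the Maurer--Cartan equation with coefficients in $B$. Modulo the Lie ideal generated by $\bigwedge^2\fa$ and the generators of degree at most $-2$, it satisfies
\begin{equation}\label{eq:dF}
\begin{gathered}
d\mathbf 1=-\tfrac12[\mathbf 1,\mathbf 1],\qquad d\xi=-[\mathbf 1,\xi],\qquad dy_j=-[\mathbf 1,y_j],\\
d(\xi\wedge\eta)\equiv\pm\big([\xi,\eta]_\fF-[\xi,\eta]_\fa\big),\qquad d(\xi y_j)\equiv\pm[\xi,y_j],\qquad d(\textstyle\bigwedge^3\fa)\equiv0 .
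\end{gathered}
\end{equation}
At $\hbar=0$ there is a morphism of dg Lie bialgebras $\varphi_0:\fF\to\LL^+(W)$ which sends $\xi\in\fa$ to $\rho(\xi)$, sends $y_j$ to $f_j$, and kills the other generators.

\begin{definition}
A \emph{candidate} in $W$ modulo $\hbar^n$ is a morphism of graded Lie bialgebras $\varphi:\fF\to\LL^+(W)$ over $\C[\hbar]/\hbar^n$ which reduces to $\varphi_0$, and whose components along the $f_j$ are those of $\varphi_0$. It is a \emph{solution} if it commutes with the differentials.
\end{definition}

Since $\fF$ is free on the conilpotent subcoalgebra $N[\hbar]/\hbar^n$, and $\LL(W)$ is cofree, a candidate is equivalent to its projection
\[
v:N\to W[1]\otimes\C[\hbar]/\hbar^n .
\]
This may be any linear map of degree zero that reduces to $\rho$.

Let $\Def(W)=\Hom(N,W[1])$, regarded as the complex of derivations $\fF\to W[1]$ along $\varphi_0$, with differential $\nabla w=dw\mp wd$. Explicitly, it is $C^\bullet(\fa,W[1])[[u_1,\dots,u_\ell]]$, and up to signs $\nabla=d+d_{\mathrm{CE}}+\sum u_j\iota_j$. Its filtration by degree in $B$ is complete, so $\mi_1$ and $\mpr$ induce quasi-isomorphisms on these complexes.

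\begin{lem}\label{lem:obstruction}
A candidate $\varphi$ is a solution if and only if the projection of $d\varphi-\varphi d$ to $W[1]$ vanishes on $N$.

Suppose that $\varphi$ is a candidate modulo $\hbar^{n+1}$ and a solution modulo $\hbar^n$, with $n\geq1$. Then $d\varphi-\varphi d=\hbar^no$ on $N$, for a cocycle $o\in\Def^1(W)$. Replacing $v$ by $v+\hbar^nw$ adds $\hbar^nw$ to $\varphi|_N$ and adds $\nabla w$ to $o$.
\end{lem}

\begin{proof}
The map $d\varphi-\varphi d$ has no components along the $f_j$. It is both a derivation and a coderivation along $\varphi$, which gives the first statement. The cobracket of $N$ vanishes modulo $\hbar$, so $o$ takes values in $\ker\delta=W[1]$. It is closed because $d\varphi-\varphi d$ anticommutes with $d$. Finally, the component of $\varphi|_N$ of length $k$ is divisible by $\hbar^{k-1}$, through the iterated cobracket. So changing $v$ at order $\hbar^n$ changes only the component of length one.
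\end{proof}

In $T$ there is an evident solution $\varphi_T$ to all orders. Its projection $v_T$ sends $\mathbf 1$ to $\hbar\pi$, sends $\xi$ to $\rho(\xi)$, and kills the other generators. Indeed, the equations of Lemma~\ref{lem:obstruction} on $\mathbf 1$, $\xi$, $\xi\wedge\eta$, $y_j$ and $\xi y_j$ are respectively the Jacobi identity, equation \eqref{eq:poisson-action}, the fact that $\rho$ is an action, the equation $\{f_j,-\}=\zeta_j$, and the invariance of $f_j$. On the other generators both sides vanish.

\begin{prop}\label{prop:solution}
There is a solution $\varphi_D$ in $D$ to all orders such that $v_D$ vanishes on $\bigwedge^2\fa$, and such that $v_D(\mathbf 1)=\hbar\Pi_1+\cdots$ for a cocycle $\Pi_1$ of class $\pi$.
\end{prop}

\begin{proof}
We construct, by induction on $n$, solutions $\varphi_D,\varphi_I,\varphi_E$ modulo $\hbar^n$ such that
\begin{equation}\label{eq:constraints}
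\ev_0\varphi_I=\mi\varphi_D,\qquad\ev_1\varphi_I=\mj\varphi_E,\qquad\mpr\varphi_E=\varphi_T,\qquad v_D|_{\bigwedge^2\fa}=0 .
\end{equation}
For $n=1$ we take $\varphi_0$ in each algebra. Given solutions modulo $\hbar^n$, lift them to candidates modulo $\hbar^{n+1}$ satisfying \eqref{eq:constraints}. This is possible because $\mpr$ and $(\ev_0,\ev_1)$ are surjective: lift $v_D$ and $v_E$ first, and then $v_I$. The three obstructions form a cocycle $o$ in the complex
\[
\mathsf P=\{(w_D,w_I,w_E)\ :\ \ev_0w_I=\mi_1w_D,\ \ev_1w_I=\mj w_E,\ \mpr w_E=0\}\subset\Def(D)\oplus\Def(I)\oplus\Def(E).
\]
This complex is acyclic. Indeed, it surjects onto the kernel of $\Def(E)\to\Def(T)$, and the kernel of this surjection is the homotopy fibre of $\Def(D)\to\Def(C)$. So $o=-\nabla w$ for some $w\in\mathsf P^0$. It remains to arrange that $w_D$ vanishes on $\bigwedge^2\fa$.

The map $v_D$ kills $\bigwedge^2\fa$, and for degree reasons it kills the generators of degree at most $-2$. These generators span a coideal of $N$, so $\varphi_D$ kills them too. By \eqref{eq:dF}, the obstruction $o_D$ then vanishes on $\bigwedge^3\fa$. This says that the component $\bigwedge^2\fa\to D^0=O^Z$ of $w_D$ is a Chevalley--Eilenberg cocycle. By hypothesis it is the $\bigwedge^2\fa$-component of $\nabla h$, for some $h:\fa\to O^Z$ in $\Def^{-1}(D)$. Replace $w$ by
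\[
w-\nabla\big(h,\ (1-\tau)\mi_1h,\ 0\big).
\]
Adding $\hbar^nw$ to the three candidates completes the induction.

At order $\hbar$, the values of $v_D,v_I,v_E$ on $\mathbf 1$ are cocycles, and the two evaluations of a cocycle in $I$ are cohomologous. So \eqref{eq:constraints} and Proposition~\ref{prop:zigzag}(1) give $[\Pi_1]=\pi$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:action}}

Write $\varphi=\varphi_D$, $\Pi=\varphi(\mathbf 1)$ and $\tilde f_j=\varphi(y_j)$. Since the cobracket kills $\mathbf 1$ and $y_j$, we have $\Pi\in\hbar D^2[[\hbar]]$ and $\tilde f_j\in f_j+\hbar O^Z[[\hbar]]$. By \eqref{eq:dF}, the map $\varphi$ restricts to a morphism of Lie bialgebras $(\fa[[\hbar]],\hbar\delta)\to\LL(D)[[\hbar]]$, and for $\xi\in\fa$ we have
\begin{equation}\label{eq:four}
d\Pi+\tfrac12[\Pi,\Pi]=0,\qquad[\Pi,\tilde f_j]=\hbar\zeta_j,\qquad(d+\ad\Pi)\varphi(\xi)=0,\qquad[\tilde f_j,\varphi(\xi)]=0 .
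\end{equation}
The first equation says that $m=m_0+\Pi$ is a star product, and it quantizes the bracket because $[\Pi_1]=\pi$. The second is the commutation relation in (3).

Apply $Q$ to $\varphi|_\fa$ modulo each power of $\hbar$, and pass to the limit. By Theorem~\ref{thm:EKT}(2), this gives a morphism of bialgebras
\[
\Psi:U_\hbar\fa\longrightarrow\TT(D)[[\hbar]].
\]
The source is concentrated in degree zero, so every letter of $\Psi(u)$ lies in $D^1$. Let $u$ act on $O[[\hbar]]$ by the scalar $\varepsilon(u)$ plus the component of $\Psi(u)$ of length one. The only nonzero brace on $D^1$ is composition, so this is an action of the algebra $U_\hbar\fa$. It deforms $\rho$.

By Lemma~\ref{lem:cocentral}, the derivation of $\TT(D)[[\hbar]]$ induced by $d+\ad\Pi$ is the commutator with $m$. By the third equation of \eqref{eq:four}, it kills $\Psi(u)$. The component of length one of this identity reads
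\[
u(a*b)=\sum(u_{(1)}a)*(u_{(2)}b).
\]
In the same way, the fourth equation shows that $[\tilde f_j,-]$, applied letter by letter, kills $\Psi(u)$. In length one this reads $u(\tilde f_j)=\varepsilon(u)\tilde f_j$. \qed

\begin{rem}\label{rem:parameters}
The bracket and the units $\mu_j$ may depend on finitely many formal parameters $s$, with the actions and the $\zeta_j$ held fixed. The proof is unchanged once every space is replaced by its power series in $s$. Indeed, $\mathsf P[[s]]$ is acyclic because it is acyclic at $s=0$, and $H^2(\fa,O^Z[[s]])=0$.
\end{rem}

\section{Quantization of group-valued moment maps}\label{sec:moment}

We now return to a quasi-Poisson $G$-variety $X$ and prove Theorem~\ref{thm:A}. We first construct the algebra together with the part of the moment map seen by characters of $G$. We then show that the rest of the moment map is determined.

\subsection{The algebra}

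Suppose that $X$ has a moment map $\mu$. For $\chi\in\Gamma$, the function $\mu_\chi$ is an invariant unit, and $\{\log\mu_\chi,-\}=\xi_\chi$ by \eqref{eq:moment}.

\begin{definition}
An \emph{abelian moment map} for a quantization $A$ is a homomorphism $\chi\mapsto k_\chi$ from $\Gamma$ to the units of $(O^G[[\hbar]],*)$ such that $k_\chi\equiv\mu_\chi$ modulo $\hbar$ and
\begin{equation}\label{eq:abelian}
k_\chi*a=e^{\hbar\xi_\chi}(a)*k_\chi\qquad(a\in O).
\end{equation}
\end{definition}

On $F^\pm(\chi)\cong A$, an element $a$ acts by left multiplication by $e^{\pm\hbar\xi_\chi/2}(a)$. So an abelian moment map is the same as a quantum moment map defined only on representations of $G/G'$. For semisimple $G$ it is no data at all.

\begin{prop}\label{prop:algebra}
The variety $X$ has a quantization. If $X$ has a moment map, then it has a quantization with an abelian moment map.
\end{prop}

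\begin{proof}
Choose $r$ as in Theorem~\ref{thm:EKT}(1), for example a sum of standard $r$-matrices. The bracket
\[
\{a,b\}_r=\{a,b\}+\tfrac12(r-r^{21})(a,b)
\]
is Poisson, because the second term has Jacobiator $-\frac14\phi$ and the cross terms vanish by invariance (see \cite{AKSM}). It is $Z$-invariant, and it satisfies \eqref{eq:poisson-action} for $\fa=\g'$. Also $H^2(\g',O^Z)=0$. Apply Theorem~\ref{thm:action}, taking $\mu_j=\mu_{\chi_j}$ for a basis $\chi_j$ of $\Gamma$, or $\ell=0$ if no moment map is given.

We obtain a module algebra $(O[[\hbar]],m_J)$ over $(U\g'[[\hbar]],J^{-1}\Delta J)$. The $Z$-invariant differential operators killing $1$ form a locally finite $\g'$-module, so their first cohomology vanishes. After conjugating by a series of such operators, we may therefore assume that the action of $\g'$ is undeformed. Now put $m=m_J\circ J^{-1}$. This product is $G$-equivariant and associative in $\widehat\A$, and its first order commutator is $\{-,-\}$. So it is a quantization.

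The $\tilde f_j$ are invariant and $J$ is counital, so $\tilde f_j*a-a*\tilde f_j=\hbar\xi_{\chi_j}(a)$ still holds for $m$. To exponentiate, work on analytic open sets where $f_j$ has a branch, and note that $*$ is strictly associative when one argument is invariant. The equation $Y'(x)=\tilde f_j*Y(x)$ with $Y(0)=1$ has a unique solution. Solving order by order shows that $Y(x)=e^{xf_j}P(x)$, where $P\in1+\hbar O^G[x][[\hbar]]$ does not depend on the branch. Put $k_{\chi_j}=\mu_jP(1)$.

Both $Y(x)*a$ and $e^{x\hbar\xi_{\chi_j}}(a)*Y(x)$ solve the same differential equation with initial value $a$. This gives \eqref{eq:abelian}. In particular the $k_{\chi_j}$ commute with one another, so they define a homomorphism on $\Gamma$.
\end{proof}

The proof used only the units $\mu_\chi$ and the equations $\{\log\mu_\chi,-\}=\xi_\chi$. By Remark~\ref{rem:parameters}, it applies to formal families of such data.

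\subsection{The moment map}

\begin{thm}\label{thm:moment}
Let $X$ have a moment map $\mu$, and let $A$ be any quantization of $X$. Every abelian moment map for $A$ extends uniquely to a quantum moment map deforming $\mu$.
\end{thm}

We first compute the obstruction spaces. Let $\mathsf T^0=O$, and let $\mathsf T^1$ be the space of $\partial$-closed vector fields. For $p\geq1$ and $s=0,1$, put
\[
\mathsf C^{p,s}=\Hom_G(\Ocal(G)^{\otimes p},\mathsf T^s),
\]
where $G$ acts on itself by conjugation. By the Peter--Weyl theorem, an element of $\mathsf C^{p,s}$ is a natural family of invariant elements of $\End(V_1\otimes\dots\otimes V_p)\otimes\mathsf T^s$. These spaces form a double complex. One differential is $\partial$. The other, $\beta$, is dual to the bar differential of $\Ocal(G)$, augmented at the identity. For example,
\[
(\beta\kappa)_{V,U}=1\otimes\kappa_U-\kappa_{V\otimes U}+\kappa_V\otimes1 .
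\]
Let $\mathsf C_0$ be the subcomplex of families which vanish when all the $V_i$ are characters.

\begin{lem}\label{lem:vanishing}
The total complex of $\mathsf C_0$ has $H^1=H^2=0$.
\end{lem}

\begin{proof}
A complex of rational $G$-modules is equivariantly homotopy equivalent to its cohomology. For the bar complex this is $\mathrm{Tor}^{\Ocal(G)}(\C,\C)=\bigwedge\g^*$. The cohomology of $\mathsf T$ is a trivial $G$-module, by Lemma~\ref{lem:complex}(2). Hence
\[
H^n(\mathsf C)=\textstyle\bigoplus_{p\geq1,\ p+s=n}(\bigwedge^p\g)^G\otimes H^s(\mathsf T).
\]
Restriction to characters maps $\mathsf C$ onto the analogous complex built from $\Ocal(G/G')$, with kernel $\mathsf C_0$. The cohomology of that complex is given by the same formula with $\g/\g'$ in place of $\g$. The map $(\bigwedge^p\g)^G\to\bigwedge^p(\g/\g')$ is an isomorphism for $p=1,2$, so the long exact sequence gives the result.
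\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
For right module endomorphisms $g$ of $V\otimes A$ and $h$ of $U\otimes A$, put
\[
g\diamond h=(g\otimes_A1_{F^+(U)})\circ(1_V\otimes h).
\]
This operation is natural and associative, and modulo $\hbar$ it is the tensor product of matrices. If $g$ and $h$ are bimodule maps $F^-\to F^+$, then it equals $g\otimes_Ah$. By \eqref{eq:lambda}, any matrix $Y\in\End(V)\otimes O$ satisfies
\begin{equation}\label{eq:commutator}
[\lambda^+(a),Y]\equiv\hbar\big(\{a,Y\}+\tfrac12e_i(a)[e_i,Y]\big)\pmod{\hbar^2}.
\end{equation}
For invariant $Y$, the right side is $\hbar(\partial Y)(a)$.

Consider natural families $K_V\equiv\mu_V$ of right module automorphisms of $V\otimes A$ which equal $k_\chi$ on characters. Say that such a family has \emph{level $n$} if $K_{V\otimes U}\equiv K_V\diamond K_U$ modulo $\hbar^n$, and if $K_V:F^-(V)\to F^+(V)$ is left linear modulo $\hbar^{n+1}$. Such families exist by semisimplicity, and each has level $1$ by \eqref{eq:moment}.

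Let $K$ have level $n\geq1$. Let $F'(V)$ be $V\otimes A$ with the left action $\lambda'$ transported from $F^-(V)$ by $K_V$. Define $\gamma$ and $\epsilon$ by
\[
K_{V\otimes U}=(1+\hbar^n\gamma_{V,U}+\cdots)(K_V\diamond K_U),\qquad\lambda'=\lambda^++\hbar^{n+1}\epsilon_V+\cdots .
\]
Both are natural and equivariant, and both vanish on characters. We show that $(\gamma,\epsilon)$ is a 2-cocycle of $\mathsf C_0$.

First, associativity of $\diamond$ gives $\beta\gamma=0$.

Second, put $\tilde\epsilon=\hbar^{-n-1}(\lambda'-\lambda^+)$. Both $\lambda'$ and $\lambda^+$ are left actions commuting with the right action. Since $n+1\geq2$, it follows that
\[
\tilde\epsilon(a*b)\equiv\lambda^+(a)*\tilde\epsilon(b)+\tilde\epsilon(a)*\lambda^+(b)\pmod{\hbar^2}.
\]
At order zero, this says that $\epsilon_V$ is a matrix of vector fields. At order one, antisymmetrize in $a$ and $b$, and use \eqref{eq:commutator} together with the invariance $[e_i,\epsilon_V]=-\Lie_i\epsilon_V$. Comparison with \eqref{eq:dP} shows that the result is $\partial\epsilon_V=0$.

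Third, $K_V\otimes_AK_U$ transports the left action of $F^-(V\otimes U)$ to that of $F'(V)\otimes_AF'(U)$, which is
\[
\lambda^++\hbar^{n+1}(\epsilon_V\otimes1+1\otimes\epsilon_U)\pmod{\hbar^{n+2}}.
\]
The map $K_V\otimes_AK_U$ agrees with $K_V\diamond K_U$ modulo $\hbar^{n+1}$, because $F'(U)$ agrees with $F^+(U)$ to that order. By \eqref{eq:commutator}, conjugation by $1+\hbar^n\gamma+\cdots$ changes this action by $-\hbar^{n+1}\partial\gamma$ modulo $\hbar^{n+2}$. Hence $\epsilon_{V\otimes U}=\epsilon_V\otimes1+1\otimes\epsilon_U-\partial\gamma_{V,U}$, that is, $\beta\epsilon=\partial\gamma$.

By Lemma~\ref{lem:vanishing} there is $\kappa\in\mathsf C_0^{1,0}$ with $\beta\kappa=\gamma$ and $\partial\kappa=\epsilon$. Replacing $K$ by $(1+\hbar^n\kappa)K$ replaces $(\gamma,\epsilon)$ by $(\gamma-\beta\kappa,\epsilon-\partial\kappa)=0$. So the new family has level $n+1$, and in the limit we obtain a quantum moment map.

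For uniqueness, let $K$ and $(1+\hbar^n\kappa+\cdots)K$ be two extensions. The same formula gives $\beta\kappa=0$ and $\partial\kappa=0$, and so $\kappa=0$ by Lemma~\ref{lem:vanishing}.
\end{proof}

This completes the proof of Theorem~\ref{thm:A}.

\section{Classification in the quasi-Hamiltonian case}\label{sec:class}

In this section $(X,\mu)$ is quasi-Hamiltonian, and we prove Theorem~\ref{thm:B}. By Theorem~\ref{thm:moment}, it suffices to classify pairs $(*,k)$ of a quantization and an abelian moment map.

We use the Cartan complex $\Omega^\bullet(X)^G\otimes S(\z^*)$. A 2-cocycle is a pair $(\omega,\nu)$ of a closed invariant 2-form and an additive map $\nu:\Gamma\to O^G$, such that $\omega(\xi_\chi,-)=d\nu_\chi$. The coboundaries are the pairs
\begin{equation}\label{eq:coboundary}
\omega=-d\alpha,\qquad\nu_\chi=\alpha(\xi_\chi),\qquad\alpha\in\Omega^1(X)^G .
\end{equation}
Since $G$ is connected and reductive, this complex computes $H^\bullet_Z(X)$. The semisimple group $G/Z$ has no complex cohomology in degrees $1$ and $2$, so $H^2_Z(X)=H^2_G(X)$.

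\subsection{The difference cocycle}

For $n\geq1$, say that $(*,k)$ and $(*',k')$ are \emph{$n$-close} if
\[
*'=*+\hbar^{n+1}b+\cdots,\qquad k'_\chi=k_\chi+\hbar^n\mu_\chi\nu_\chi+\cdots .
\]
Then $b$ is a Hochschild cocycle and $\nu$ is additive. By Lemma~\ref{lem:complex}(3), there is a unique invariant 2-form $\omega$ with $\sigma(\omega)(a,a')=b(a,a')-b(a',a)$. We call $(\omega,\nu)$ the \emph{difference} of the two pairs at order $n$.

\begin{lem}\label{lem:difference}
\leavevmode
\begin{enumerate}
\item The difference is a cocycle.
\item If it vanishes, then the pairs become $(n+1)$-close after an equivalence congruent to $1$ modulo $\hbar^{n+1}$.
\item If $(*',k')$ is the image of $(*,k)$ under an equivalence $1+\hbar^n\sigma(\alpha)+\cdots$, then the pairs are $n$-close, with difference \eqref{eq:coboundary}.
\item If \eqref{eq:coboundary} vanishes, then $(*,k)$ has an automorphism $1+\hbar^n\sigma(\alpha)+\cdots$.
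\end{enumerate}
\end{lem}

\begin{proof}
(1) Subtract the two associativity equations, and antisymmetrize at order $\hbar^{n+2}$. The associator does not contribute, since $\Phi\equiv1$ modulo $\hbar^2$. The result is $d_\pi\sigma(\omega)=0$, so $d\omega=0$ by Lemma~\ref{lem:complex}. Next subtract the two equations \eqref{eq:abelian}. At order $\hbar^{n+1}$ this gives
\[
\sigma(\omega)(\log\mu_\chi,a)+\{\nu_\chi,a\}=0 .
\]
Now $H_{\log\mu_\chi}=\xi_\chi$ and $\{\nu_\chi,a\}=-d\nu_\chi(H_a)$. Since the $H_a$ span, we obtain $\omega(\xi_\chi,-)=d\nu_\chi$.

(2) The cocycle $b$ is symmetric, so it is the coboundary of a differential operator killing $1$. We may choose this operator to be invariant, since $G$ is reductive.

(3) Let $P=\sigma(\alpha)$. The commutator changes at order $\hbar^{n+1}$ by $-\partial P=-\sigma(d\alpha)$, and $\nu_\chi=P(\log\mu_\chi)=\alpha(\xi_\chi)$.

(4) The form $\alpha$ is closed and invariant. So on each component of $X$, the map $\xi\mapsto\alpha(\xi)$ is a constant, invariant linear form on $\g$. It vanishes on $\z$, and hence it is zero. A local primitive $h$ of $\alpha$ is therefore $\g$-invariant. The operator $a\mapsto\hbar^{-1}(a*h-h*a)$ depends only on $\alpha$. It is an equivariant derivation of $*$ with leading term $\sigma(\alpha)$, and it kills $k_\chi$ by \eqref{eq:abelian}. Multiply it by $\hbar^n$ and exponentiate.
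\end{proof}

\subsection{A universal family}

Choose cocycles $(\omega_i,\nu_i)$ representing a basis of $H^2_G(X)$, and let $s_i$ be formal parameters. Put $\omega=\sum s_i\omega_i$ and $\nu=\sum s_i\nu_i$. The map $\sigma$ is defined for any invariant bivector $\varpi$, and we write it as $\sigma_\varpi$. Let $\varpi(x)$ solve
\[
\frac{d\varpi}{dx}=\sigma_\varpi(\omega),\qquad\varpi(0)=\{-,-\}.
\]
It is a power series in $s$, with coefficients polynomial in $x$.

We claim that $\varpi(x)$ satisfies \eqref{eq:jacobi}, and that $\varpi(x)(\log\mu_\chi+x\nu_\chi,-)=\xi_\chi$. Suppose that both hold modulo $(s)^n$. The $x$-derivative of the Jacobiator is a constant multiple of $d_\varpi\sigma_\varpi(\omega)$. It vanishes modulo $(s)^{n+1}$, by Lemma~\ref{lem:complex}(1) applied over $\C[s]/(s)^n$ to the closed forms $\omega_i$. Likewise, the $x$-derivative of $\varpi(x)(\log\mu_\chi+x\nu_\chi,a)$ is congruent to $\omega(\xi_\chi,H_a)-d\nu_\chi(H_a)=0$. The claim follows by induction.

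Apply Proposition~\ref{prop:algebra} to the family $\varpi(1)$, with the units $\mu_\chi e^{\nu_\chi}$. We obtain a family of pairs $(*_s,k_s)$. Substituting any series $s\in\hbar H^2_G(X)[[\hbar]]$ gives a pair quantizing the original $(X,\mu)$. By construction, the family has the following property:
\begin{equation}\label{eq:KS}
\text{if } s'-s=\hbar^nz+\cdots,\text{ then the two pairs are $n$-close, with difference }\textstyle\sum z_i(\omega_i,\nu_i).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We show that every pair $(*,k)$ is equivalent to $(*_s,k_s)$ for a unique $s\in\hbar H^2_G(X)[[\hbar]]$.

After an equivalence, $(*,k)$ is $1$-close to $(*_0,k_0)$, since their first order products differ by a symmetric cocycle. Suppose that it is $n$-close to $(*_s,k_s)$. By \eqref{eq:KS}, we can change $s$ at order $\hbar^n$ so that the difference is a coboundary. By Lemma~\ref{lem:difference}(3) and (2), an equivalence congruent to $1$ modulo $\hbar^n$ then makes the pairs $(n+1)$-close. This process converges, which proves existence.

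Now suppose that $s'-s=\hbar^nz+\cdots$ with $z\neq0$, and that $S=1+\hbar^jS_j+\cdots$ is an equivalence from $(*_s,k_s)$ to $(*_{s'},k_{s'})$. We may take $1\leq j\leq n$, allowing $S_j=0$. The products agree modulo $\hbar^{j+1}$, so $S_j$ is an invariant vector field $\sigma(\alpha)$. If $j<n$, then the difference at order $j$ is zero. By Lemma~\ref{lem:difference}(3) and (4), we can then compose $S$ with an automorphism to increase $j$. So we may assume that $j=n$. But then $\sum z_i(\omega_i,\nu_i)$ is a coboundary, which is a contradiction.
\end{proof}

\section{Examples}

We end by comparing our theorems with some known constructions.

\subsection{Conjugacy classes and symmetric pairs}

A semisimple conjugacy class $X=G/L$ is smooth and affine, and it is quasi-Hamiltonian with the inclusion as moment map \cite{AMM}. Here $H^2_G(X)=(\fl^*)^L$. So its quantizations depend on $\dim(\fl^*)^L$ formal power series, whether or not $L$ is a Levi subgroup.

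In particular, let $G$ be simple and simply connected, and let $L=G^\theta$ for a nontrivial inner involution $\theta$. Then there is one parameter if the pair is Hermitian, and the quantization is unique otherwise. This is the same dichotomy as for quantum symmetric pairs in \cite{DNTY}.

\subsection{Punctured surfaces}

For $G$ semisimple, the space $X=G^{2g}$ of framed local systems on a once-punctured surface of genus $g\geq1$ is quasi-Hamiltonian, and $H^2_G(X)=0$. So the quantization of $X$ by fusion \cite{LS2} is the only one, and it has a unique quantum moment map. On the other hand $H^3_G(X)\neq0$. Thus, even in the quasi-Hamiltonian case, existence is not a consequence of the vanishing of obstruction spaces.

\subsection{Irregular defects}

Let $L\subset G$ be a Levi subgroup, and let $U_\pm$ be the unipotent radicals of two opposite parabolic subgroups with Levi factor $L$. Boalch's fission spaces $G\times L\times(U_+\times U_-)^n$ parametrize the Stokes data of irregular connections, and they are smooth affine quasi-Hamiltonian $(G\times L)$-varieties \cite{Boa}. By Theorem~\ref{thm:A}, each of them gives a braided module category over $\Rep_q(G\times L)$, and hence a skein theory whose line defects are modelled on an irregular singularity.

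\begin{thebibliography}{DNTY}

\bibitem[ABM]{ABM} A.~Alekseev, H.~Bursztyn, E.~Meinrenken, \emph{Pure spinors on Lie groups}, Ast\'erisque 327 (2009).

\bibitem[AKSM]{AKSM} A.~Alekseev, Y.~Kosmann-Schwarzbach, E.~Meinrenken, \emph{Quasi-Poisson manifolds}, Canad. J. Math. 54 (2002).

\bibitem[AMM]{AMM} A.~Alekseev, A.~Malkin, E.~Meinrenken, \emph{Lie group valued moment maps}, J. Differential Geom. 48 (1998).

\bibitem[BK]{BK} M.~Balagovi\'c, S.~Kolb, \emph{Universal K-matrix for quantum symmetric pairs}, J. Reine Angew. Math. 747 (2019).

\bibitem[BZBJ]{BZBJ} D.~Ben-Zvi, A.~Brochier, D.~Jordan, \emph{Quantum character varieties and braided module categories}, Selecta Math. 24 (2018).

\bibitem[BZSV]{BZSV} D.~Ben-Zvi, Y.~Sakellaridis, A.~Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[BCG]{BCG} M.~Bertelson, M.~Cahen, S.~Gutt, \emph{Equivalence of star products}, Classical Quantum Gravity 14 (1997).

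\bibitem[Boa]{Boa} P.~Boalch, \emph{Geometry and braiding of Stokes data; fission and wild character varieties}, Ann. of Math. 179 (2014).

\bibitem[CJR]{CJR} E.~Y.-Y.~Chen, D.~Jordan, I.~Romaidis, \emph{Skein theory, line defects, and quantum symmetric pairs}, arXiv:2609.18902.

\bibitem[DNTY]{DNTY} K.~De Commer, S.~Neshveyev, L.~Tuset, M.~Yamashita, \emph{Comparison of quantizations of symmetric spaces: cyclotomic Knizhnik--Zamolodchikov equations and Letzter--Kolb coideals}, Forum Math. Pi 11 (2023).

\bibitem[DTT]{DTT} V.~Dolgushev, D.~Tamarkin, B.~Tsygan, \emph{The homotopy Gerstenhaber algebra of Hochschild cochains of a regular algebra is formal}, J. Noncommut. Geom. 1 (2007).

\bibitem[DM]{DM} J.~Donin, A.~Mudrov, \emph{Dynamical Yang--Baxter equation and quantum vector bundles}, Comm. Math. Phys. 254 (2005).

\bibitem[Dri]{Dri} V.~Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and on a group that is closely connected with $\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$}, Leningrad Math. J. 2 (1991).

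\bibitem[EE1]{EE1} B.~Enriquez, P.~Etingof, \emph{Quantization of Alekseev--Meinrenken dynamical $r$-matrices}, Amer. Math. Soc. Transl. Ser. 2, 210 (2003).

\bibitem[EE2]{EE2} B.~Enriquez, P.~Etingof, \emph{On the invertibility of quantization functors}, J. Algebra 289 (2005).

\bibitem[EEM]{EEM} B.~Enriquez, P.~Etingof, I.~Marshall, \emph{Quantization of some Poisson--Lie dynamical $r$-matrices and Poisson homogeneous spaces}, Contemp. Math. 433 (2007).

\bibitem[EK1]{EK1} P.~Etingof, D.~Kazhdan, \emph{Quantization of Lie bialgebras, I}, Selecta Math. 2 (1996).

\bibitem[EK2]{EK2} P.~Etingof, D.~Kazhdan, \emph{Quantization of Lie bialgebras, II}, Selecta Math. 4 (1998).

\bibitem[FRS]{FRS} T.~Franke, I.~Runkel, V.~Schomerus, \emph{Braided module categories from small braidings}, arXiv:2611.16900.

\bibitem[Hal]{Hal} G.~Halbout, \emph{Quantization of $r$-$Z$-quasi-Poisson manifolds and related modified classical dynamical $r$-matrices}, preprint (2008).

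\bibitem[Hin]{Hin} V.~Hinich, \emph{Tamarkin's proof of Kontsevich formality theorem}, Forum Math. 15 (2003).

\bibitem[Jor]{Jor} D.~Jordan, \emph{Quantized multiplicative quiver varieties}, Adv. Math. 250 (2014).

\bibitem[Kol]{Kol} S.~Kolb, \emph{Braided module categories via quantum symmetric pairs}, Proc. Lond. Math. Soc. 121 (2020).

\bibitem[Kon]{Kon} M.~Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. 66 (2003).

\bibitem[LS1]{LS1} D.~Li-Bland, P.~\v{S}evera, \emph{Quasi-Hamiltonian groupoids and multiplicative Manin pairs}, Int. Math. Res. Not. (2011).

\bibitem[LS2]{LS2} D.~Li-Bland, P.~\v{S}evera, \emph{On deformation quantization of Poisson--Lie groups and moduli spaces of flat connections}, Int. Math. Res. Not. (2015).

\bibitem[LV]{LV} J.-L.~Loday, B.~Vallette, \emph{Algebraic operads}, Springer, 2012.

\bibitem[Pri]{Pri} J.~P.~Pridham, \emph{Quantisation of derived Poisson structures}, arXiv:1708.00496.

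\bibitem[Pul]{Pul} J.~Pulmann, \emph{Pentagon equation in deformation quantization of character varieties}, arXiv:2610.35446.

\bibitem[Tam1]{Tam1} D.~Tamarkin, \emph{Another proof of M.~Kontsevich formality theorem}, arXiv:math/9803025.

\bibitem[Tam2]{Tam2} D.~Tamarkin, \emph{Quantization of Lie bialgebras via the formality of the operad of little disks}, Geom. Funct. Anal. 17 (2007).

\end{thebibliography}

\end{document}
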